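# Singular sets and joint regularity in Hartogs-type theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed pluripolar set in $\mathbb C^2$ that has pseudoconvex complement but is not complete pluripolar. It follows that the cross theorem of Jarnicki and Pflug can create new singularities, even when the prescribed set is already the singular set of a holomorphic function on the whole envelope. We prove that new singularities always lie in the pluripolar hull of the prescribed set.

We also settle the problem of whether a function that is subharmonic in one variable and harmonic in the other must be subharmonic. The answer is no, even when all subharmonic slices are $C^1$. It is yes when they are $C^{1,\alpha}$ for some $\alpha>0$.

## 1. Background and results

Throughout, $\mathbb D$ is the unit disc and "psh" means plurisubharmonic.

### 1.1. Pluripolar singular sets

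A relatively closed subset $S$ of a pseudoconvex domain $W$ is *pseudoconcave* if $W\setminus S$ is pseudoconvex. The pluripolar pseudoconcave sets are exactly the pluripolar singular sets of holomorphic functions. A set is *complete pluripolar* in $W$ if it equals $\{u=-\infty\}$ for some psh function $u\not\equiv-\infty$ on $W$.

Let $D_j\subset\mathbb C^{n_j}$ be pseudoconvex domains, let $A_j\subset D_j$ be locally pluriregular, and put
$$X=\bigcup_{j=1}^N A_1\times\dots\times D_j\times\dots\times A_N,\qquad \widehat X=\Big\{\sum_j\omega_{A_j,D_j}(z_j)<1\Big\},$$
where $\omega$ is the relative extremal function. Let $M\subset\widehat X$ be relatively closed and pluripolar. Let $X'$ be the union of those fibers $\{a'\}\times D_j\times\{a''\}$ of $X$ in which $M$ is pluripolar. The omitted parameters $(a',a'')$ form a pluripolar set.

Building on [ChS, Ch], Jarnicki and Pflug [JP] proved that there is a pluripolar pseudoconcave set $\widehat M\subset\widehat X$ with the following properties:

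- $\widehat M\cap X'\subset M$.
- Every separately holomorphic function on $X\setminus M$ agrees on $X'\setminus M$ with a holomorphic function on $\widehat X\setminus\widehat M$.
- $\widehat M$ is the singular set of this family of extensions.

The theorem does not locate $\widehat M$ away from the cross. For analytic $M$ it is known that $\widehat M\subset M$ [JP2]. This raises two questions.

1. Is every pluripolar pseudoconcave set complete pluripolar?
2. If $M$ is pseudoconcave, must $\widehat M\subset M$?

The first belongs to the structure theory of these sets; see [Sa1, LS, Sa2]. Its answer is positive in one variable, by Evans' theorem, and for analytic hypersurfaces. It is also positive for the graph of a function with polar singularities together with the singular fibers [EW], and for certain Wermer-type sets [EE]. I know of no earlier answer to either question in general. Both answers are negative.

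**Theorem A.** *There are a closed pluripolar set $S\subset\mathbb C^2$ with $\mathbb C^2\setminus S$ pseudoconvex, and a closed analytic disc $\mathcal D\subset\mathbb C^2$, embedded and $C^\infty$ up to the boundary, such that*
$$\mathcal D\cap S=\partial\mathcal D .$$

**Corollary.**

(a) *$S$ is not complete pluripolar.*

(b) *$S\cup\mathcal D$ is also pluripolar and pseudoconcave. Thus two different pluripolar singular sets can coincide outside a ball.*

(c) *There is a cross with $\widehat X=\mathbb C^2$ for which $M=S$ gives $\widehat M\supsetneq M$.*

(d) *There is a pluripolar pseudoconcave set $S^*\subset\mathbb C^2$ such that every psh function on $\mathbb C^2$ that is $-\infty$ on $S^*$ is $-\infty$ on a dense set.*

Failure of completeness is the only source of new singularities.

**Theorem B.** *In the setting above, every psh function on $\widehat X$ that is $-\infty$ on $M$ is $-\infty$ on $\widehat M$. In particular, $\widehat M\subset M$ whenever $M$ is complete pluripolar in $\widehat X$.*

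### 1.2. The subharmonic–harmonic problem

Separately harmonic functions are harmonic (Lelong [Le]). Separately subharmonic functions need not be subharmonic (Wiegerinck [Wi]). The remaining case goes back to Arsove's 1966 paper [Ar] and was posed by Wiegerinck and Zeinstra [WZ]:

> If $u(x,y)$ is subharmonic in $x$ and harmonic in $y$, is $u$ subharmonic?

The answer was known to be yes under each of the following hypotheses:

- $u$ has a locally integrable minorant [Ar].
- All slices $u(\cdot,y)$ are $C^2$ (Kołodziej–Thorbiörnson [KT]).
- The pointwise Laplacians of the slices satisfy certain finiteness and continuity conditions [Ri].

Cegrell and Sadullaev [CS] showed that $u$ is always subharmonic off a product of two closed nowhere dense sets. An affirmative answer was claimed in arXiv:0905.0712, but the problem is treated as open in [Ri] and, in November 2026, in [Ka].

**Theorem C.** *There is a function $u:\mathbb D\times\mathbb D\to\mathbb R$ such that $u(\cdot,y)$ is subharmonic and $C^1$ for every $y$, $u(x,\cdot)$ is harmonic for every $x$, and $u^+$ is not locally integrable. In particular, $u$ is not subharmonic.*

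Adding dummy variables gives examples in all dimensions $m,n\ge2$. The regularity in Theorem C is optimal on the Hölder scale.

**Theorem D.** *Let $\Omega\subset\mathbb R^m$ and $D\subset\mathbb R^n$ be domains, $m,n\geq2$. Let $u:\Omega\times D\to\mathbb R$ be subharmonic in $x$ and harmonic in $y$. Call $y$ regular if $u(\cdot,y)\in C^{1,\alpha}_{\rm loc}(\Omega)$ for some $\alpha=\alpha(y)>0$. If the regular points are dense in some nonempty open set $D_0\subset D$, then $u$ is continuous and subharmonic.*

Sections 2–3 and Sections 4–5 can be read independently.

## 2. Proof of Theorem A

As in Wermer's construction [We], $S$ is a limit of thin neighborhoods of algebraic curves. Here each neighborhood will contain the boundary of a disc and avoid most of its interior.

For a rational function $f=R/P$ on $\mathbb C^2$, with $R,P$ coprime, put
$$\Omega(f)=\{|R|<|P|\}.$$
This is the set of points at which $f$ is holomorphic and $|f|<1$. It is pseudoconvex.

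Fix $q=(0,1)$. Let $f$ be a rational function, $g$ a polynomial, and $h:\overline{\mathbb D}\to\mathbb C^2$ a smooth embedding. Call $(f,g,h)$ *admissible* if $f$ is holomorphic in a neighborhood $U$ of $h(\overline{\mathbb D})$ and:

- **(A1)** $h(\overline{\mathbb D})=U\cap\{g=0,\ |f|\le2\}$, and $|f(h(\zeta))|=2$ exactly when $|\zeta|=1$.
- **(A2)** $dg\neq0$ on $h(\overline{\mathbb D})$, and $dg\wedge df\ne0$ on $h(\partial\mathbb D)$.
- **(A3)** $q\in\Omega(f)$ and $g(q)\ne0$.

The image of $h$ is a complex curve, but $h$ itself need not be holomorphic.

Conditions (A1) and (A2) are stable in the following sense. Suppose that holomorphic functions $g_m$ converge uniformly to $g$ near the disc. Then, for a smaller $U$ and large $m$, there are embeddings $h_m\to h$ in $C^\infty$ such that $(f,g_m,h_m)$ satisfies (A1) and (A2).

Indeed, near the disc, $g$ is a submersion both on $\{|f|\le2\}$ and on its boundary. So a relative neighborhood of the disc in $\{|f|\le2\}$ has smooth coordinates $(\zeta,\eta)\in\overline{\mathbb D}\times\{|\eta|<\eta_0\}$, with $g=\eta$ and $h(\zeta)=(\zeta,0)$. The implicit function theorem solves $g_m=0$ as $\eta=\eta_m(\zeta)$, with $\eta_m\to0$ in $C^\infty$.

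**Lemma 1.** *Let $(f,g,h)$ be admissible. Let $B\ni q$ be a ball, $\varepsilon>0$, $\ell\in\mathbb N$ and $0<s<1$. There are an admissible triple $(\tilde f,\tilde g,\tilde h)$ and a psh function $v$ on $\mathbb C^2$ such that:*

1. *$\|\tilde h-h\|_{C^\ell}<\varepsilon$ and $\tilde h(s\overline{\mathbb D})\subset\Omega(\tilde f)$;*
2. *$\Omega(f)\cap B\subset\Omega(\tilde f)$;*
3. *$v\le0$ on $B$, $v\le-1$ on $B\setminus\Omega(\tilde f)$, and $v(q)>-\varepsilon$.*

*Proof.* Multiplying $g$ and the pair $(R,P)$ by small constants, assume that $|g|,|P|,|R|\le1$ on $B$. We choose parameters $K,\lambda,m,k$, in this order.

**Step 1: the new disc.** Choose an integer $K\ge2$, and then $\lambda>2$, with
$$\frac2K\log_2|P(q)|>-\varepsilon,\qquad (\lambda/2)^K<\lambda. \tag{1}$$
For an integer $m\ge4$ put
$$T=(f/\lambda)^m,\qquad \tau=(2/\lambda)^m,\qquad a=2\lambda^{-m}.$$
Thus $T/\tau=(f/2)^m$ and $T/a=f^m/2$. As $m\to\infty$, $T\to0$ uniformly near the disc and at $q$. Fix $m$ so large that:

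- the disc $U\cap\{g=T,\ |f|\le2\}$ has a parametrization $\tilde h$ as above, with $\|\tilde h-h\|_{C^\ell}<\varepsilon$;
- $g(q)\ne T(q)$;
- the following inequality holds, as it does for large $m$ by (1):
$$(3/\tau)^K a\le1. \tag{2}$$

Put $\tilde g=P^m(g-T)=P^mg-(R/\lambda)^m$. This is a polynomial with $|\tilde g|\le2$ on $B$ and $\tilde g(q)\neq0$.

**Step 2: a model function.** For an integer $k\ge6$ and independent variables $t,\eta$, set
$$L(t,\eta)=1-(\eta-t)(t/a)^k,\qquad F(t,\eta)=\frac{2(t/\tau)^{Kk}}{L(t,\eta)}.$$
As a polynomial in $t$, $L$ has constant leading coefficient. Division therefore gives $F=Q+A/L$, with polynomials $Q,A$ and $\deg_tA\le k$. Define
$$G(t,\eta)=\frac{A(t,\eta)}{L(t,\eta)}+Q(\eta,\eta)=F(t,\eta)-Q(t,\eta)+Q(\eta,\eta).$$
Then
$$L(t,t)=1,\qquad G(t,t)=2(t/\tau)^{Kk}. \tag{3}$$

Let $|\eta|\le1$. For $|t|\ge2$ we have $|L|\ge\frac12(|t|/a)^k$. By (2), it follows that $|F|\le4\cdot2^{-k}$ for $2\le|t|\le3$.

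The function $A/L$ is holomorphic for $|t|\ge2$ and vanishes at infinity. Hence $Q$ is the Cauchy integral of $F$ over $|t|=3$, and $|Q|\le12\cdot2^{-k}$ for $|t|\le2$. The maximum principle then gives $|A/L|\le16\cdot2^{-k}$ for $|t|\ge2$. Consequently
$$|G|<1\ \text{ if }|t|\ge2,\qquad |G-F|\le\tfrac12\ \text{ if }|t|\le2\text{ and }L\ne0. \tag{4}$$

**Step 3: the new rational function.** Put $\tilde f=G(T,g)$, and from now on write $L$ for $L(T,g)$. By (3), $\tilde f$ is holomorphic near the new disc, and
$$\tilde f=2(f/2)^{mKk}\quad\text{on }U\cap\{\tilde g=0\}.$$
So the new triple satisfies (A1) and (A2). The map $\tilde h$ does not depend on $k$, and $|f|<2$ on $\tilde h(s\overline{\mathbb D})$. Hence assertion 1 holds for large $k$.

By (4), at every point of $B\setminus\Omega(\tilde f)$ where $P\ne0$,
$$|T|<2\quad\text{and}\quad |L|\le4|T/\tau|^{Kk}. \tag{5}$$
On $\Omega(f)\cap B$, however, $|g-T|\le2$ and $|T/a|\le\frac12$, so
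$$|L|\ge\tfrac12>4|T/\tau|^{Kk}. \tag{6}$$
This proves assertion 2, and with it (A3).

**Step 4: the potential.** The function
$$\Pi=P^{m(k+1)}L=P^{m(k+1)}-\tilde g\,(R^m/2)^k$$
is a polynomial with $|\Pi|\le2$ on $B$. Define
$$v=\frac1k\log_2\Big|\frac{P\tilde g}{5}\Big|+\frac{2}{mKk}\log_2\Big|\frac\Pi4\Big|.$$
Both terms are psh on $\mathbb C^2$ and nonpositive on $B$.

Take a point of $B\setminus\Omega(\tilde f)$. If $P=0$ there, then $v=-\infty$. Otherwise (5) holds, and there are two cases.

- If $|T|\le2a$, then $|T/\tau|\le4\cdot2^{-m}\le2^{-m/2}$. Thus $|\Pi|\le4\cdot2^{-mKk/2}$, and the second term is at most $-1$.
- If $2a<|T|<2$, then (2) and (5) give
$$|g-T|=|1-L|\,|a/T|^k\le2^{-k}+4\big(2^{K-1}\tau^{-K}a\big)^k\le5\cdot2^{-k}.$$
So the first term is at most $-1$.

Finally, (6) holds at $q$, so $\liminf_{k\to\infty}v(q)\ge\frac2K\log_2|P(q)|>-\varepsilon$. Assertion 3 therefore holds for large $k$. ∎

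*Proof of Theorem A.* Start with the admissible triple $f_1=2z$, $g_1=w$, $h_1(\zeta)=(\zeta,0)$. Let $B_j$ be the ball of radius $j+1$ about $0$. Apply Lemma 1 repeatedly with
$$B=B_j,\qquad \ell=j,\qquad s=s_j=\frac j{j+1},\qquad \varepsilon=\varepsilon_j\le\frac{2^{-j}}{10}.$$
This gives triples $(f_{j+1},g_{j+1},h_{j+1})$ and functions $v_j$.

Put $\Omega_j=\Omega(f_j)\cap B_j$. All the discs lie in $B_1$, so $h_{j+1}(s_j\overline{\mathbb D})$ is a compact subset of $\Omega_{j+1}$. Let $d_j>0$ be its distance to $\partial\Omega_{j+1}$. At all later stages $i>j$ we also require $\varepsilon_i\le2^{-i}d_j$.

The pseudoconvex open sets $\Omega_j$ increase, so their union is pseudoconvex. Let $S$ be its complement.

On each ball, all but finitely many $v_j$ are nonpositive, and $\sum v_j(q)>-\infty$. Hence $\sum v_j$ is psh on $\mathbb C^2$ and is not identically $-\infty$. At each point of $S$ we have $v_j\le-1$ for all large $j$. So $S$ is pluripolar.

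The maps $h_j$ converge in $C^\infty$ to a map $h$, which is an embedding because it is $C^1$-close to $h_1$. The tangent planes of $\mathcal D=h(\overline{\mathbb D})$ are limits of complex lines. Thus $\mathcal D$ is an analytic disc, and it lies in $B_1$.

By the choice of the $\varepsilon_i$, $h(s_j\overline{\mathbb D})\subset\Omega_{j+1}$ for every $j$. Hence $h(\mathbb D)\cap S=\emptyset$.

Finally, suppose that $|\zeta|=1$ and $h(\zeta)\in\Omega_j$. Then $h_i(\zeta)\in\Omega_j\subset\Omega(f_i)$ for large $i$. This contradicts $|f_i(h_i(\zeta))|=2$. So $\partial\mathcal D\subset S$. ∎

## 3. Consequences for the cross theorem

*Proof of the Corollary.* (a) By the maximum principle, a psh function that is $-\infty$ on $\partial\mathcal D$ is $-\infty$ on $\mathcal D$.

(b) By the same observation, $S\cup\mathcal D$ is pluripolar. The set $\mathcal D\setminus S$ is a closed complex hypersurface in the pseudoconvex domain $\mathbb C^2\setminus S$. Its complement there is pseudoconvex.

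(c) Let $D_1=D_2=\mathbb C$ and $A_1=A_2=\{|\zeta-5|<1\}$. Then $\widehat X=\mathbb C^2$ and $X\cap\mathcal D=\emptyset$. By (b), some holomorphic function has $\mathbb C^2\setminus(S\cup\mathcal D)$ as its domain of existence. This function is holomorphic on $X\setminus S$. The identity theorem gives $\widehat M\supset S\cup\mathcal D$.

(d) Take $p\in\mathcal D\setminus S$ and a dense sequence $(q_i)$ in $\mathbb C^2$. Choose $\lambda_i>0$ so large that $S_i=q_i+\lambda_i(S-p)$ misses the ball of radius $i$ about $0$. The locally finite union $S^*=\bigcup S_i$ is pluripolar and pseudoconcave. A psh function that is $-\infty$ on $S_i$ is $-\infty$ at $q_i$. ∎

For Theorem B we use Słodkowski's local maximum principle [Sl]. If $Y$ is pseudoconcave in $W\subset\mathbb C^2$, $C\subset W$ is compact, and $\psi$ is psh near $C$, then
$$\max_{Y\cap C}\psi=\max_{Y\cap\partial C}\psi, \tag{7}$$
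where $\max\emptyset=-\infty$. We apply (7) to two-dimensional slices of $\widehat M$, which are pseudoconcave.

*Proof of Theorem B.* Let $u$ be psh on $\widehat X$ and $-\infty$ on $M$. Let $Z$ be the closure in $\widehat X$ of $\widehat M\cap\{u>-\infty\}$. We show that $Z=\emptyset$.

**Step 1: $\widehat X\setminus Z$ is pseudoconvex.** We use the Hartogs-figure criterion [DG]. Consider a biholomorphically embedded unit polydisc with coordinates $(z,w)$, where $w\in\mathbb D$ and $|z|$ is the maximum norm. Suppose that its Hartogs figure $\{|z|<r\}\cup\{|w|>1-r\}$ lies in $\widehat X\setminus Z$. The polydisc then lies in $\widehat X$, and we must show that it misses $Z$.

Otherwise it contains a point $(z^0,w^0)\in\widehat M$ at which $u$ is finite. Fix $s\in(|z^0|,1)$. In the plane $z=\zeta z^0/|z^0|$ take
$$C=\{r/2\le|\zeta|\le s,\ |w|\le1-r/2\},\qquad \psi=\varepsilon u-\log|\zeta|.$$
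On $\widehat M\cap\partial C$ we have $\psi=-\infty$, except possibly where $|\zeta|=s$. For small $\varepsilon>0$, the value of $\psi$ at $(z^0,w^0)$ exceeds its maximum over $\widehat M\cap\partial C$. This contradicts (7).

**Step 2: $Z\cap X'=\emptyset$.** Let $p\in\widehat M\cap X'$, and take a fiber of $X'$ through $p$. Since $\widehat M$ is pluripolar in this fiber, some complex line through $p$ in the fiber meets $\widehat M$ in a polar set.

Choose affine coordinates $(z,w)$ centered at $p$, with this line as the $w$-axis. A polar set misses almost every circle with a given center. So there is a small polydisc $V\times\{|w|\le r\}\subset\widehat X$ such that $\widehat M$ misses $V\times\{|w|=r\}$. Put
$$U(z)=\max\{u(z,w):(z,w)\in\widehat M,\ |w|\le r\}.$$
This function is upper semicontinuous. Apply (7) over discs in complex lines of $V$, with $\psi$ equal to $u$ minus a harmonic polynomial in the disc variable. It follows that $U$ is psh or identically $-\infty$.

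Now $U(z)=-\infty$ whenever the disc $\{z\}\times\{|w|\le r\}$ lies in a fiber of $X'$. These $z$ form a nonpluripolar set, because the $A_j$ are locally pluriregular. Hence $U\equiv-\infty$, and $p\notin Z$.

**Step 3.** By [JP, Lemma 9], every continuous separately holomorphic function on $X'$ extends holomorphically to $\widehat X$. The set $X'$ is nonpluripolar and lies in the connected set $\widehat X\setminus Z$. So every holomorphic function on $\widehat X\setminus Z$ extends to $\widehat X$. By Step 1, $Z=\emptyset$. ∎

## 4. Proof of Theorem C

As in Wiegerinck's example [Wi], $u$ is a series of products, $u=\sum\varphi_j(x)h_j(y)$. The new point is that all the measures $\Delta\varphi_j$ have positive densities with respect to one fixed measure. This lets the $(j+1)$-st term absorb the negative Laplacian of the $j$-th term.

Write $x=x_1+ix_2$, $y=y_1+iy_2$ and $Q=[-1,1]^2$. Let $\|\cdot\|$ be the supremum norm on $Q$. For $\delta>0$ put
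$$\beta_\delta(x)=\begin{cases}e^{\pi x_2/\delta}\sin(\pi x_1/\delta),&0\le x_1\le\delta,\\0,&\text{otherwise.}\end{cases}$$
This function is nonnegative and locally Lipschitz. Its Laplacian is $(\pi/\delta)e^{\pi x_2/\delta}$ times length measure on the lines $x_1=0$ and $x_1=\delta$.

We shall choose positive sequences with
$$\delta_1=\eta_0=\tfrac1{10},\qquad \delta_{j+1}\le\delta_j/10,\qquad \eta_j\le\eta_{j-1}/10.$$
We first record facts that hold for any such choice.

### The functions of $x$

Let $\xi_k$ be independent and uniformly distributed on $\{0,1\}$. Let $\nu$ be the distribution of $\sum_k\xi_k\delta_k$, and let $\mathcal C$ be its support. Let $\nu_j$ be the distribution of $\sum_{k\ne j}\xi_k\delta_k$. These measures have no atoms. Put
$$\varphi_j(x)=\int\beta_{\delta_j}(x-s)\,d\nu_j(s),\qquad N_j=\Big(1+\frac\pi{\delta_j}\Big)e^{\pi/\delta_j},\qquad m_j(x_2)=\frac{2\pi}{\delta_j}e^{\pi x_2/\delta_j}.$$

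**(X1)** *$\varphi_j$ is nonnegative and $C^1$, $\varphi_j+|\nabla\varphi_j|\le N_j$ on $Q$, and $\Delta\varphi_j=m_j(x_2)\,d\nu(x_1)\,dx_2$.*

The gradient of $\beta_{\delta_j}$ is locally bounded and is continuous off two vertical lines. Since $\nu_j$ has no atoms, $\varphi_j$ is $C^1$. The formula for $\Delta\varphi_j$ holds because $\nu_j$ and its translate by $\delta_j$ add up to $2\nu$.

**(X2)** *For each $x\in Q$, $\varphi_j(x)\le2\delta_{j+1}N_j$ for all large $j$.*

If $x_1\notin\mathcal C$, then $\varphi_j(x)=0$ for large $j$. Let $x_1\in\mathcal C$ and $s\in\operatorname{supp}\nu_j$. If their first $j-1$ digits do not all agree, then $|x_1-s|>\delta_j$, so $\beta_{\delta_j}(x-s)=0$. Otherwise $x_1-s$ is within $2\delta_{j+1}$ of $0$ or $\delta_j$, and the Lipschitz bound applies.

**(X3)** *On $I_j=[0.4\,\delta_j,\,0.6\,\delta_j]\times[0,\frac12]$ we have $\varphi_j\ge2^{-j}$, and $\varphi_k=0$ for all $k>j$.*

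This follows from $\nu_j([0,\delta_j/9])=2^{1-j}$ and $\mathcal C\cap(\delta_j/9,\delta_j)=\emptyset$.

### The functions of $y$

Let $E_0=\{0\}$ and $E_j=E_{j-1}+\{-2\eta_{j-1},2\eta_{j-1}\}$. Distinct points of $E_j$ are at least $30\eta_j$ apart. Put
$$T_j=\{y\in Q:\operatorname{dist}(y_1,E_j)<\eta_j\},\qquad \psi_j(y)=\sum_{e\in E_{j-1}}\beta_{4\eta_{j-1}}(y-e+2\eta_{j-1}).$$
The function $\psi_j$ is continuous and nonnegative. It vanishes on the lines $y_1\in E_j$, is harmonic off them, and is positive on $\overline{T_{j-1}}$.

**(Y1)** *The sets $T_j$ are pairwise disjoint.*

If $k>j$ and $y\in T_k$, then $\operatorname{dist}(y_1,E_j)$ differs from $2\eta_j$ by at most $2\sum_{i>j}\eta_i<\eta_j$.

**(Y2)** *For each $y\in Q$ and all large $j$, either $\psi_j(y)=0$ or $\operatorname{dist}(y_1,E_j)\le3\eta_j$.*

If $\psi_k(y)\ne0$ for infinitely many $k$, then $\operatorname{dist}(y_1,E_j)\le2\sum_{i\ge j}\eta_i\le3\eta_j$ for every $j$.

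### The induction

Let $J_j=T_{j-1}\cap\{|y_2|\le\frac12\}$. Suppose that $\delta_1,\dots,\delta_j$, $\eta_0,\dots,\eta_{j-1}$ and harmonic polynomials $h_1,\dots,h_{j-1}$ have been chosen. They determine $N_j,m_j,\psi_j,I_j,J_j$. We make four further choices, in order.

**(i)** Choose $c_j>0$ so large that
$$\Big(2^{-j}c_j\inf_{J_j}\psi_j-\sum_{k<j}N_k\|h_k\|\Big)\,|I_j|\,|J_j|\ge j, \tag{8}$$
where $|\cdot|$ is area, and, if $j\ge2$,
$$c_j\,m_j(x_2)\,\psi_j(y)\ge m_{j-1}(x_2)\,\|h_{j-1}\|\qquad(|x_2|\le1,\ y\in T_{j-1}). \tag{9}$$

**(ii)** Choose $\eta_j$ so small that $N_jc_j\psi_j(y)\le2^{-j}$ whenever $y\in Q$ and $\operatorname{dist}(y_1,E_j)\le3\eta_j$.

**(iii)** The compact set $Q\setminus T_j$ is a finite union of disjoint closed rectangles, and $\psi_j$ is harmonic near it. By Runge's theorem, choose a harmonic polynomial $h_j$ with
$$0\le h_j-c_j\psi_j\le2^{-j}/N_j\quad\text{on }Q\setminus T_j. \tag{10}$$

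**(iv)** Choose $\delta_{j+1}$ so small that $2\delta_{j+1}N_j\|h_j\|\le2^{-j}$.

When all choices have been made, the functions $\varphi_j$ are determined. Define
$$u(x,y)=\sum_{j\ge1}\varphi_j(x)h_j(y).$$

### Verification

*Fix $x$.* By (X2) and (iv), $\varphi_j(x)\|h_j\|\le2^{-j}$ for large $j$. The series converges uniformly in $y$, so $u(x,\cdot)$ is harmonic.

*Fix $y$.* By (Y1), (Y2), (ii) and (10), $N_j|h_j(y)|\le2^{1-j}$ for large $j$. So the series converges in $C^1$ as a function of $x$.

If $y\notin T_j$, then $h_j(y)\ge0$, and the $j$-th term is subharmonic. There is at most one $j$ with $y\in T_j$. For that $j$, (9) and (10) give
$$m_j(x_2)h_j(y)+m_{j+1}(x_2)h_{j+1}(y)\ge0 .$$
By (X1), the sum of the $j$-th and $(j+1)$-st terms is subharmonic. Hence $u(\cdot,y)$ is subharmonic.

Finally, (X3), (8) and (10) give $\int_{I_j\times J_j}u\ge j$. All the sets $I_j\times J_j$ lie in one compact subset of $\mathbb D\times\mathbb D$. So $u^+$ is not locally integrable. ∎

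## 5. Proof of Theorem D

The main tool is a quantitative version of the Radó–Král theorem [Kr], which says that a $C^1$ function harmonic off its zero set is harmonic. In the next lemma $B_r=B(0,r)\subset\mathbb R^m$.

**Lemma 2.** *Let $0<\alpha<1$. There are constants $c\in(0,1)$ and $C$, depending only on $m$ and $\alpha$, with the following property. Let $\mu$ be a positive measure on $B_3$ with $\mu(B_3\cap B(x,r))\le r^{m-1+\alpha}$ for all balls. Let $K\subset B_3$ be relatively closed, and let $0<\varepsilon<1$. Suppose that $a$ is continuous and*
$$|a|\le1,\quad |\Delta a|\le\mu\ \text{ on }B_3,\qquad |a|\le\varepsilon\ \text{ on }K,\qquad |\Delta a|\le\varepsilon\mu\ \text{ on }B_3\setminus K.$$
*Then there is a harmonic function $H$ on $B_1$ with $|a-H|\le C\varepsilon^c$ on $B_{1/2}$.*

*Proof.* We may assume that $\varepsilon$ is small. Let $\sigma$ be a signed measure with $|\sigma|\le\mu$. The growth bound implies that its Newtonian potential $p_\sigma$, normalized by $\Delta p_\sigma=\sigma$, has $C^{1,\alpha}(B_3)$ norm at most $C$. Splitting the integral at distance $r$ also gives
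$$|p_\sigma|+|\nabla p_\sigma|\le C\big(r^\alpha+r^{1-m}|\sigma|(B_3)\big)\quad\text{on }B_3,\qquad 0<r<1. \tag{11}$$
Since $a-p_{\Delta a}$ is bounded and harmonic, $\|a\|_{C^{1,\alpha}(B_{5/2})}\le C$.

**Step 1: remove the mass where the gradient is not small.** Define $\eta$ by $\eta^{2+m/\alpha}=\varepsilon^\alpha$, and let $Z_1=K\cap B_2\cap\{|\nabla a|>\eta\}$. The $\varepsilon$-neighborhood of $Z_1$ lies in
$$W=B_{9/4}\cap\{|a|\le C\varepsilon,\ |\nabla a|>\eta/2\}.$$
Take a grid of cubes whose side $\ell$ is a small constant times $\eta^{1/\alpha}$. In a cube that meets $W$, some partial derivative of $a$ has modulus at least $\eta/(4\sqrt m)$ throughout. So $W$ occupies volume at most $C\ell^{m-1}\varepsilon/\eta$ in that cube. Therefore $|W|\le C\varepsilon\eta^{-1-1/\alpha}$.

A maximal $\varepsilon$-separated subset of $Z_1$ has at most $C\varepsilon^{-m}|W|$ points. It follows that
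$$\mu(Z_1)\le C\varepsilon^\alpha\eta^{-1-1/\alpha}.$$

Let $\sigma$ be the restriction of $\Delta a$ to the open set $Z=(B_2\setminus K)\cup Z_1$. Its total variation satisfies the same bound. By (11) with $r=\eta^{1/\alpha}$, we get $|p_\sigma|+|\nabla p_\sigma|\le C\eta$.

The $C^1$ function $b=a-p_\sigma$ is harmonic on $Z$. Hence it is harmonic on $B_2\cap\{|\nabla b|>\theta\}$, where $\theta=(C+1)\eta$.

**Step 2: approximate $b$.** Fix a smooth convex function $\Phi_0$ on $[0,\infty)$ that vanishes on $[0,2]$, has $\Phi_0''>0$ on $(2,5)$, and is affine on $[5,\infty)$. Put
$$\Phi(v)=\theta\,\Phi_0(|v|/\theta),\qquad A=\{3\theta\le|\nabla b|\le4\theta\}.$$
The function $\Phi(\nabla b)$ is bounded by $C$ and smooth on $B_2$, because it vanishes near every point where $|\nabla b|\le\theta$. Moreover
$$\Delta\,\Phi(\nabla b)=\sum_i\operatorname{Hess}\Phi\,(\partial_i\nabla b,\partial_i\nabla b)\ge\frac1{C\theta}|\nabla^2b|^2\,\mathbf 1_A.$$
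Integrating against a fixed cutoff function gives $\int_{A\cap B_1}|\nabla^2b|^2\le C\theta$.

Let $\chi$ be smooth with values in $[0,1]$, equal to $0$ on $[0,3]$ and to $1$ on $[4,\infty)$. The smooth vector field $V=\chi(|\nabla b|/\theta)\nabla b$ satisfies
$$|\nabla b-V|\le4\theta,\qquad |\operatorname{div}V|\le C|\nabla^2b|\,\mathbf 1_A.$$
Let $H$ be harmonic on $B_1$ with the boundary values of $b$, and put $e=b-H\in H_0^1(B_1)$. By Poincaré's inequality,
$$\int_{B_1}|\nabla e|^2=\int_{B_1}(\nabla b-V)\cdot\nabla e-\int_{B_1} e\operatorname{div}V\le C\theta^{1/2}\|\nabla e\|_2.$$
Hence $\|e\|_2^2\le C\theta$. The Lipschitz constant of $e$ on $B_{3/4}$ is at most $C$, so $|e|\le C\theta^{1/(m+2)}$ on $B_{1/2}$. Since $a-H=e+p_\sigma$, the lemma follows. ∎

We also need Hartogs' lemma for harmonic functions, which goes back to [Le].

**Lemma 3.** *Let $H_k$ be harmonic on a ball $B$, with $|H_k|\le C\Lambda^k$. If $\limsup_k|H_k(x)|^{1/k}\le\rho$ for every $x\in B$, then $\limsup_k\sup_{B'}|H_k|^{1/k}\le\rho$ for every $B'\Subset B$.*

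*Proof.* Locally, the $H_k$ extend holomorphically to a fixed neighborhood in $\mathbb C^m$, with comparable bounds. The upper regularization of $\limsup k^{-1}\log|H_k|$ is at most $\log\rho$ at all real points outside a pluripolar set. Since $\mathbb R^m$ is locally pluriregular, the bound holds at every real point. Now apply the usual Hartogs lemma. ∎

*Proof of Theorem D.* The function $u$ is Borel, being Borel in $x$ and continuous in $y$. Let $\mu_y=\Delta_xu(\cdot,y)$. Suppose that $u$ is locally bounded on a product $O\times Y$ of open sets, and let $0\le\chi\in C_c^\infty(O)$. By Fubini's theorem,
$$y\mapsto\int\chi\,d\mu_y=\int u(x,y)\,\Delta\chi(x)\,dx\quad\text{is nonnegative and harmonic on }Y. \tag{12}$$
If $Y$ is connected, Harnack's inequality then shows that any two of the measures $\mu_y$, $y\in Y$, are comparable on $O$.

Fix domains $D_1\Subset D_2\Subset D$ with $D_1\cap D_0\neq\emptyset$. Let $O\subset\Omega$ be the largest open set such that $u$ is locally bounded on $O\times D_1$. Suppose, for a contradiction, that $K=\Omega\setminus O$ is nonempty.

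**Step 1: two Baire arguments.** The sets $\{x\in K:u(x,\cdot)\ge-N\text{ on }D_2\}$, $N\in\mathbb N$, are relatively closed and cover $K$. So there is a ball $B\Subset\Omega$ meeting $K$ such that $u$ is bounded below on $(K\cap B)\times D_2$. The slice at a regular point of $D_1$ is bounded on $B$. By Harnack's inequality,
$$u\text{ is bounded on }(K\cap B)\times D_1. \tag{13}$$

Similarly, the relatively closed sets $\{y:u(\cdot,y)\le N\text{ on }B\}$ cover $D_0\cap D_1$. One of them contains a ball $V\subset D_0\cap D_1$. This ball contains a regular point, so Harnack's inequality shows that $u$ is locally bounded on $B\times V$.

Let $Y$ be the largest domain with $V\subset Y\subset D_1$ such that $u$ is locally bounded on $B\times Y$. For a regular $y\in V$, subtract a first-order Taylor polynomial from $u(\cdot,y)$ and test against a cutoff function. This gives, for some $\alpha\in(0,1)$,
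$$\mu_y(B\cap B(x,r))\le C_y\,r^{m-1+\alpha}. \tag{14}$$
By comparability, (14) holds for every $y\in Y$ with the same $\alpha$. In particular, all these slices are continuous on $B$.

It suffices to prove that $Y=D_1$. Then $B\subset O$, contradicting $B\cap K\ne\emptyset$.

**Step 2: enlarging $Y$.** If $Y\ne D_1$, some point of $Y$ is closer to $\partial Y$ than to $\partial D_1$. After translating and dilating, we may assume that $0\in Y$ and
$$\operatorname{dist}(0,\partial Y)=1<R=\operatorname{dist}(0,\partial D_1).$$
Expand $u(x,y)=\sum_ka_k(x,y)$, for $|y|<R$, in homogeneous harmonic polynomials in $y$.

Let $g$ be harmonic near $\{|y|\le r\}$. Its $k$-th homogeneous part $g_k$ is an integral of $g$ against a zonal harmonic. Hence, for $|\omega|=1$,
$$|g_k(\omega)|\le C(k+1)^n\,r^{-k}\cdot\big(\text{mean of }|g|\text{ on }|y|=r\big). \tag{15}$$
If $g\ge0$, the mean equals $g(0)$.

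Fix $\rho\in(1/R,1)$. With $c$ from Lemma 2, put
$$\rho_1=\rho^{c/2}\in(\rho,1),\qquad \Lambda=1/\rho_1 .$$
Let $B'=B(x_0,3s)\Subset B$. For $|\omega|=1$, the function $a=a_k(\cdot,\omega)$ is continuous on $B'$, by dominated convergence.

Apply (15) to $u(x,\cdot)$ and to the functions in (12). Taking $r\in(1/\Lambda,1)$ gives
$$|a|\le C\Lambda^k,\qquad|\Delta a|\le C\Lambda^k\mu_0\qquad\text{on }B'.$$
Taking $r\in(1/\rho,R)$, and using (13) and the definition of $O$, gives
$$|a|\le C\rho^k\ \text{ on }K\cap B',\qquad |\Delta a|\le C\rho^k\mu_0\ \text{ on }B'\setminus K.$$
The constants do not depend on $k$ or $\omega$.

Let $(\omega_k)$ be any sequence of unit vectors. By (14), we may rescale and apply Lemma 2 to $a_k(\cdot,\omega_k)/(C'\Lambda^k)$, with $\varepsilon=\rho^k$ and a suitable constant $C'$. We obtain harmonic functions $H_k$ with
$$|a_k(\cdot,\omega_k)-H_k|\le C\Lambda^k\rho^{ck}=C\rho_1^k\quad\text{on }B(x_0,s/2).$$
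In particular, $|H_k|\le C\Lambda^k$ there.

Each $u(x,\cdot)$ is harmonic for $|y|<R$, and $1/R<\rho_1$. Hence $\limsup|H_k(x)|^{1/k}\le\rho_1$ for every $x\in B(x_0,s/2)$. By Lemma 3, and because $(\omega_k)$ is arbitrary,
$$\limsup_{k\to\infty}\ \sup\big\{|a_k(x,\omega)|^{1/k}:\ x\in B(x_0,s/4),\ |\omega|=1\big\}\le\rho_1.$$
The number $\rho_1$ does not depend on $x_0$ or $s$. So $u$ is locally bounded on $B\times\{|y|<1/\rho_1\}$. Since $1<1/\rho_1<R$, this contradicts the maximality of $Y$.

Thus $K=\emptyset$. Letting $D_1$ exhaust $D$, we see that $u$ is locally bounded on $\Omega\times D$. By (12), every slice now satisfies (14) locally, and is therefore continuous. The functions $u(x,\cdot)$ are locally equicontinuous, so $u$ is continuous. Finally, $\Delta u=\Delta_xu\ge0$ in the sense of distributions, so $u$ is subharmonic. ∎
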